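\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\B{\mathbb{B}}
\def\m{\mathfrak{m}}
\def\fol{\mathscr{F}}
\def\G{\mathscr{G}}

\begin{document}

\title[On the algebraic multiplicity of foliations]{On the algebraic multiplicity of isolated singularities of holomorphic foliations and the failure of its topological invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the algebraic multiplicity of a one-dimensional holomorphic foliation is not a topological invariant, even at an isolated singularity. For every sufficiently large $n$ divisible by $8$, we construct two polynomial vector fields on $\C^n$, with isolated zeros at the origin, whose foliations are topologically equivalent and whose multiplicities differ by one.
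\end{abstract}
\maketitle

\section{Introduction}

Let $\fol$ be the foliation of $(\C^n,0)$ defined by a holomorphic vector field $v=\sum P_i\,\partial/\partial z_i$ with an isolated zero. Its two basic numerical invariants are the \emph{Milnor number} and the \emph{algebraic multiplicity},
\[
\mu(\fol,0)=\dim_\C\frac{\mathcal O_{n,0}}{(P_1,\ldots,P_n)},\qquad \nu(\fol,0)=\min_i\operatorname{ord}_0P_i .
\]
Two germs are \emph{topologically equivalent} if a germ of homeomorphism of $(\C^n,0)$ sends the leaves of one onto the leaves of the other. Camacho, Lins Neto and Sad \cite{CSL} showed that such an equivalence preserves $\mu$ in every dimension. Fern\'andez-P\'erez, Costa and Rosas \cite{FCR} later defined $\mu$ along compact components of the singular set and studied the invariance of that number.

The corresponding problem for $\nu$ is the analogue for foliations of Zariski's multiplicity question. It was posed by Mattei for $n=2$, and the invariance of $\nu$ in arbitrary dimension is Conjecture 1 of C\^amara, Reis and Sampaio \cite{CRS}. In the plane, it was proved for generalized curves in \cite{CSL}, for wider classes in \cite{GM,CRS}, and for bi-Lipschitz equivalences in \cite{Rosas2}. In arbitrary dimension, Rosas \cite{Rosas1} proved it for $C^1$ equivalences, and it is shown in \cite{CRS} that having a nonzero eigenvalue is a topological property.

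Our aim is to show that the conjecture is false. \emph{For every sufficiently large $n$ divisible by $8$ there are topologically equivalent foliations $\fol$, $\fol'$ of $(\C^n,0)$, with isolated singularities, such that $\nu(\fol',0)=\nu(\fol,0)+1$} (see Theorem \ref{main}). It follows that the Milnor number of \cite{FCR}, taken along the singular set that appears after one blow-up, is not a topological invariant of the germ either (see Corollary \ref{cor}).

Counterexamples to Zariski's question for hypersurfaces were recently announced in the preprints \cite{OAI}. They do not settle our problem, since for $n\geq3$ a function does not define a foliation by curves, and we do not use their theorems. Our vector fields have the form $hR+eQ$, where $R$ is a weighted Euler field. They become regular on a quotient of the weighted blow-up, and their multiplicity is read from the germ of $h$ at an orbifold point of order $17$. The problem thus becomes an equivariant one, and we solve it with a single polynomial carrying two different actions of $\Z/17$.

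Several ideas come from earlier work. From the first preprint in \cite{OAI} we borrow the scheme of Sections \ref{exa} and \ref{lattices}: matching spectra modulo $2$ by a cotangent identity, realizing weights by chains, and reaching an integral isometry through tensor powers and strong approximation. The relation used there is found by computer, whereas the group action gives one that can be checked by hand. Section \ref{knots} adapts the theory of simple knots \cite{Levine,Trotter,Kearton} and of surgery in codimension two \cite{Matsumoto,Freedman}; see \cite{Stoltzfus} for invariant knots up to concordance. The vanishing argument in \S\ref{proofglobal} follows Libgober \cite{Libgober}.

The paper is organized as follows. In Section \ref{defi} we introduce the vector fields and compute their multiplicity. Section \ref{exa} gives the two actions. In Section \ref{lattices} we make the Milnor lattices equivariantly isometric, and in Section \ref{knots} we pass from this isometry to a diffeomorphism. The main theorem is proved in Section \ref{final}.

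\section{Foliations defined by weighted homogeneous pairs}\label{defi}

Put $\zeta=e^{2\pi i/17}$. A \emph{marking} of $\C^m$ assigns to each variable $x_i$ a \emph{character} $a_i\in\{1,\ldots,16\}$. The group $\Gamma\cong\Z/17$ generated by $\gamma=\operatorname{diag}(\zeta^{a_i})$ acts freely outside the origin. We write $\m$ for the maximal ideal at the origin and $\B$ for the closed unit ball of $\C^m$.

\begin{definition}
A function $g$ is \emph{semi-invariant} if $g\circ\gamma=\zeta^3g$. A monomial $x^\kappa$ of a holomorphic semi-invariant function satisfies $\sum a_i\kappa_i\in\{3,20,37,\ldots\}$. We call it \emph{low} if $\sum a_i\kappa_i=3$.
\end{definition}

Let $n=m+2$. Give the coordinates $x_i,y,z$ of $\C^n$ the weights $17-a_i$, $7$, $17$, and let $R$ be the corresponding Euler field. If $m_w$ is the number of coordinates of weight $w$, we assume in this section that
\begin{equation}\label{hier}
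m_w>2\sum_{w'>w}m_{w'}\qquad(1\le w\le16).
\end{equation}
In particular, some $x_i$ has character $3$. Let $d,e$ be positive integers with
\[
d\equiv-3,\quad e\equiv13\pmod{17},\qquad d\equiv0,\quad e\equiv-1\pmod{16!}.
\]
A \emph{pair} $(h,Q)$ consists of a weighted homogeneous polynomial $h$ of degree $d$ and a polynomial vector field $Q$ with $[R,Q]=(d+e)Q$. We denote by $\fol_{h,Q}$ the foliation of
\[
v=hR+eQ .
\]
We describe pairs by their restrictions to $z=1$.

\begin{lemma}\label{mult}
Suppose that $h(x,y,1)$ contains $y^2$. Then $v$ has order $1+(d+3)/17$ if $h(x,0,1)$ has a low monomial, and order $1+(d+20)/17$ otherwise.
\end{lemma}
\begin{proof}
A monomial $x^\kappa y^jz^l$ of $h$ has ordinary degree $(d+\sum a_i\kappa_i+10j)/17$. The order of $Q$ exceeds $(d+e)/17$, and $e>37$.
\end{proof}

Let $\C^*$ act on $(\C^n\setminus0)\times\C$ with the above weights and with weight $-e$ on the last coordinate $\tau$. The quotient is an orbifold $\mathcal V$, in which $E=\{\tau=0\}$ is a weighted projective space. The field $h\,\partial/\partial\tau+Q$ is homogeneous, so it defines a foliation $\G=\G_{h,Q}$ of $\mathcal V$. As $e$ is prime to all the weights,
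\begin{equation}\label{cover}
\C^n\setminus0\longrightarrow\mathcal V\setminus E,\qquad u\longmapsto[u,1],
\end{equation}
is an unramified covering of degree $e$, and $u\to0$ exactly when $[u,1]\to E$. The pull-back of $\G$ is $\fol_{h,Q}$, because at $\tau=1$ we have
$v=e(h\,\partial_\tau+Q)+h(R-e\tau\partial_\tau)$.
Thus $v$ has an isolated zero whenever $\G$ is regular along $E$. Let $p\in E$ be the point given by the $z$-axis. Its isotropy group is $\Gamma$.

\begin{definition}
Let $\xi$ be the generator of $\G$ in an orbifold chart. The pair is \emph{stable} at a point of $E$ if, for some $j\geq1$, the functions $\tau,\xi\tau,\ldots,\xi^{j-1}\tau$ vanish there with independent differentials, while $\xi^j\tau$ does not vanish.
\end{definition}

This is Morin's condition \cite{Morin} on the tangency of $\G$ with $E$. It is open in the point and the pair, and it implies that $\G$ is regular. If $\bar Q$ is the field induced by $Q$ in the chart of $E$ and $h_j=\bar Q^jh$, then $(\tau,\ldots,\xi^j\tau)=(\tau,h_0,\ldots,h_{j-1})$ as ideals.

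\begin{lemma}\label{generic}
Given $N$, if $d$ is large, every pair is a limit of pairs which have the same $N$-jet at $p$ and are stable on $E\setminus p$.
\end{lemma}
\begin{proof}
By Serre's vanishing theorem, for large $d$ the pairs with zero $N$-jet at $p$ realize, at every other point, all jets of order $16n$ compatible with the isotropy group. We treat separately the strata of $E\setminus p$ on which this group has order $\ell$, where $1\le\ell\le16$. We choose first $Q$ and then $h$.

Let $\ell=1$. For generic $Q$, the field $\bar Q$ has finitely many zeros on the stratum, and a generic $h$ does not vanish at them. At any other point the values of $h_0,\ldots,h_{n-1}$ can be prescribed. Sard's theorem then gives stability.

Let $\ell\geq2$, and let $\delta$ be the number of weights divisible by $\ell$. The stratum has dimension $\delta-1$. By \eqref{hier}, each nontrivial character of $\Z/\ell$ occurs in the tangent space more than $2\delta$ times. The congruences on $d,e$ show that $h$ is invariant and that, along the stratum, $\bar Q$ lies in the eigenspace of the weights $\equiv1\pmod\ell$. So a generic $\bar Q$ has no zero there. Moreover, $h_j$ has weight $-j$ modulo $\ell$.

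An equivariant flow box shows that, at a given point, we can prescribe the values of the $h_j$ with $\ell\mid j$. For $\ell\nmid j$ we can prescribe the restriction of $dh_j$ to an invariant hyperplane transverse to $\bar Q$, within an eigenspace of dimension at least $2\delta$. Hence, for generic $h$, the functions $h_0,h_\ell,\ldots,h_{(\delta-1)\ell}$ successively cut the stratum transversally, and have no common zero on it. Also, the $\delta$ covectors $dh_j$ with $j<\ell\delta$ in a given nonzero class modulo $\ell$ are independent at every point of the stratum, since dependence has codimension greater than $\delta$. Different classes lie in different eigenspaces, so the pair is stable.
\end{proof}

\begin{lemma}\label{normal}
There is $\epsilon>0$ with the following property. For every pair $(h,Q)$ close to $(3y^2,\partial_y)$, there are equivariant holomorphic coordinates $(x,c,y)$ on $\mathcal V$, centered at $p$ and covering a neighborhood of $\B\times\{|c|\le\epsilon^3\}\times\{|y|\le2\epsilon\}$, in which
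\begin{equation}\label{cusp}
\G\text{ is generated by }\partial_y,\qquad E=\{c=y^3+g(x)y\}.
\end{equation}
The coordinates and the semi-invariant function $g=g_{h,Q}$ depend holomorphically on the pair. For the pair $(3y^2+G(x),\partial_y)$ we have $g=G$, and for a pair with the same $2N$-jet at $p$ we have $g\equiv G\pmod{\m^N}$.
\end{lemma}
\begin{proof}
Follow each leaf to $y=0$, and use the values of $x$ and $-\tau$ there as first integrals $x,c$. Then $E$ is a graph $c=H(x,y)$ with $H$ close to $y^3$. For $(3y^2+G,\partial_y)$ we get $H=y^3+Gy$.

By the versality of the unfolding of $y^3$ \cite{CFU}, a holomorphic change of $y$, depending on $(x,h,Q)$, gives $H=y^3+g(x)y+g_1(x)$. The change is unique if it is required to be the identity for $(3y^2,\partial_y)$. It is therefore equivariant and defined over a neighborhood of all of $\B$. We replace $c$ by $c-g_1$.

Along a segment of pairs with fixed $2N$-jet, the derivative $\dot H$ vanishes to order greater than $2N$. It is congruent to $\dot gy+\dot g_1$ modulo $3y^2+g$. Since $g(0)=0$, division by this polynomial gives $\dot g\in\m^N$.
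\end{proof}

If the pair is stable on $E\setminus p$, then \eqref{cusp} shows that $g$ has no singular zero other than the origin.

\section{Examples}\label{exa}

In this section and the next we consider semi-invariant polynomials $f(x)$ with an isolated critical point which are weighted homogeneous of degree one. Their rational weights $q_i$ are unrelated to the weights of $R$. All sums of polynomials are taken in disjoint variables.

\begin{example}\label{chains}
Fix $\alpha\in\Z/17$. A variable of type $[i,j]$ has weight $(137i+j)/685$ and character $4i+j\alpha$ modulo $17$. An arrow $x\xrightarrow{k}x'$ stands for the monomial $x^kx'$. Consider the six chains
\[
\begin{array}{c|l}
+&[0,1];\qquad [2,1]\xrightarrow{2}[1,-2]\xrightarrow{5}[0,10];\\
&[2,-1]\xrightarrow{2}[1,2]\xrightarrow{4}[1,-8]\xrightarrow{5}[0,40]\\[3pt]\hline
-&[0,5];\qquad [1,1]\xrightarrow{4}[1,-4]\xrightarrow{5}[0,20];\qquad [1,-1]\xrightarrow{5}[0,5].
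\end{array}
\]
Each ends with a variable $x$ of type $[0,j]$. Complete it with $x^{680/j}u+u^{137}$, where $u$ is a new variable of weight $1/137$ and character $3$. Note that $17$ divides $680/j$. We obtain semi-invariant chain polynomials of degree one, with isolated critical points. All the characters are nonzero if $\alpha\notin\{0,1,2,4,8,9,13,15\}$.

Call the first variable of a chain its \emph{head}. Let $F_\alpha^+$ be the sum of the three $+$ chains and of the three $-$ chains with their heads set equal to zero. Define $F_\alpha^-$ by exchanging the signs. Apart from their three heads, $F^+_\alpha$ and $F^-_\alpha$ have variables with the same weights and characters.
\end{example}

\begin{example}\label{seed}
Let $\langle a,a'\rangle$ be the monomial $xx'$ with characters $a,a'$ and weights $1/5,4/5$. For a prime $\ell\neq17$ with $\ell\ge5$, let $\langle\ell\rangle$ be $x^\ell$, with character $3/\ell$ modulo $17$. Put
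\begin{align*}
f_0&=F_7^++F_{14}^++F_5^-+F_{16}^-+\langle1,2\rangle+\langle7,13\rangle+\langle5\rangle+\langle7\rangle+\langle11\rangle,\\
f_0'&=F_7^-+F_{14}^-+F_5^++F_{16}^++\langle5,15\rangle+\langle8,12\rangle+\langle5\rangle+\langle7\rangle+\langle11\rangle.
\end{align*}
This is one polynomial with two markings. The characters of the heads are
\[
\begin{array}{c|cccc}
\alpha&7&14&5&16\\\hline
+&7,15,1&14,5,11&5,13,3&16,7,9\\
-&1,11,14&2,1,7&8,9,16&12,3,5.
\end{array}
\]
For both $f_0$ and $f_0'$, the heads and the quadratic terms together have the characters
\[
1,1,2,3,5,5,7,7,8,9,11,12,13,14,15,16 .
\]
So, after renumbering the variables, $f_0$ and $f'_0$ are functions on the same marked space. The monomial $\langle1,2\rangle$ of $f_0$ is low. On the other hand, $f_0'$ has no low monomial. Its quadratic terms are not low, and in its cubic terms $x^2x'$ the variable $x$ has character $13$, $3$, $7$ or $9$.
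\end{example}

The denominators of the $q_i$ are prime to $17$, so we can reduce the $q_i$ modulo $17$. The maps
\[
\phi=\operatorname{diag}(e^{2\pi iq_i}),\qquad
\sigma=\operatorname{diag}(e^{2\pi i(q_i-6a_i)/17}),\qquad
\beta=\operatorname{diag}(\zeta^{a_i-3q_i})
\]
preserve $f$. Here $\phi$ is the monodromy and $\sigma^{17}=\phi$. Conversely, $\sigma=\beta^{-6}\phi^j$, where $j$ is an inverse of $17$ modulo the denominators. For $f_0$ and $f_0'$ the order of $\sigma$ is odd and squarefree.

Let $x^\kappa$ run through a monomial basis of the Jacobian algebra. Put $\operatorname{sp}(\kappa)=\sum(\kappa_i+1)q_i$, and let $\beta_\kappa$ be the eigenvalue of $\beta$ on $x^\kappa dx_1\wedge\cdots\wedge dx_m$.

\begin{lemma}\label{spectrum}
The multiset of pairs $(\beta_\kappa,\operatorname{sp}(\kappa)\bmod2)$ is the same for $f_0$ and $f_0'$.
\end{lemma}
\begin{proof}
The Koszul complex of the partial derivatives gives
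\[
S(l,u):=\sum_\kappa\beta_\kappa^l\,e^{\pi iu\operatorname{sp}(\kappa)}
=\prod_i\frac{z_i-e^{\pi iu}}{1-z_i},\qquad z_i=\zeta^{l(a_i-3q_i)}e^{\pi iuq_i},
\]
as meromorphic functions of $u$. By Fourier inversion it suffices to prove $S=S'$ for all integers $l,u$. Each quadratic term contributes $e^{\pi iu}$, so only the heads contribute to $S/S'$. If $17\mid l$, the two products are identical.

Let $17\nmid l$. For a head of type $[i,j]$ the corresponding $z$-value is $\eta^iz^j$, where $\eta=e^{\pi iu/5}$ and $z=\zeta^{l(\alpha-4)}e^{\pi iu/685}$. Its order is divisible by $17$, so its factor is finite and nonzero. There are three cases.

If $u$ is even, all these factors equal $-1$.

If $u$ is an odd multiple of $5$, the factor of $\langle5\rangle$ vanishes. The sum $S$ of each other summand is finite, so $S=S'=0$.

Otherwise $\eta$ is a primitive tenth root of unity, and the factors are values of $C(z)=-(1+z)/(1-z)$. We have $C(-z)=1/C(z)$, $C(1/z)=-C(z)$ and $C(z^5)=\prod_{\omega^5=1}C(\omega z)$. The fifth roots of unity are $1,\eta^{\pm2},-\eta^{\pm1}$, whence
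\[
C(z)\,C(\eta^2z)\,C(\eta^2z^{-1})=C(z^5)\,C(\eta z)\,C(\eta z^{-1}).
\]
Thus the heads of $F_\alpha^+$ and $F_\alpha^-$ contribute equally for each $\alpha$.
\end{proof}

\section{The Milnor lattices}\label{lattices}

Let $L=\tilde H_{m-1}(f^{-1}(1),\Z)$. Its Seifert form $\Theta$ is unimodular and, with a suitable convention, $\Theta(x,y)=(-1)^m\Theta(y,\phi x)$. Since $\phi$ has odd order, it has a square root $\rho$ among its powers. The form $b(x,y)=\Theta(x,\rho y)$ is unimodular, $(-1)^m$-symmetric and $\sigma$-invariant. The intersection form is $\pm b(x,(\rho-\rho^{-1})y)$. We use two classical facts.
\begin{enumerate}
\item The triple $(L,b,\sigma)$ of a sum is the tensor product of the triples of the summands, up to a sign that depends only on the numbers of variables \cite{Sakamoto}.
\item Suppose that $1$ is not an eigenvalue of $\phi$. Then $H^{m-1}(f^{-1}(1))$ is a pure Hodge structure polarized by the intersection form. The residues of the forms $x^\kappa dx/(f-1)^j$ with $\lceil\operatorname{sp}(\kappa)\rceil=j$ give a basis of its Hodge quotient of index $m-j$ \cite{Steenbrink}. Hence the parities of the $\lceil\operatorname{sp}(\kappa)\rceil$ give the signs of the hermitian intersection form on each eigenspace of $\sigma$.
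\end{enumerate}

\begin{proposition}\label{isometry}
For every sufficiently large $m$ there are a marking of $\C^m$ satisfying \eqref{hier} and semi-invariant weighted homogeneous polynomials $f,f'$, with isolated critical points, such that:
\begin{enumerate}
\item $f$ has a low monomial and $f'$ has none;
\item $1-\phi$ is invertible on their Milnor lattices $L,L'$;
\item some isomorphism $L\to L'$ preserves the intersection forms and commutes with $\sigma$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{local}
The triples $(L_0,b,\sigma)$ and $(L_0',b',\sigma)$ of $f_0$ and $f_0'$ are isomorphic over $\mathbb R$ and over every $\Z_\ell$.
\end{lemma}
\begin{proof}
Because of $\langle7\rangle+\langle11\rangle$, the orders of the eigenvalues of $\sigma$ and $\phi$ are odd multiples of $77$. So $1-\sigma$, $\sigma-\sigma^{-1}$ and $1-\phi$ are invertible on both lattices. The assertion over $\mathbb R$ follows from Lemma \ref{spectrum} and fact (2). In particular the two representations of $\langle\sigma\rangle$ have the same character.

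We next compare the $\Z_\ell[\sigma]$-modules. If $\ell$ does not divide the order of $\sigma$, the character determines the module. Otherwise the Sylow subgroup $P$ has order $\ell$, and the group ring is a product of rings $\mathcal O[P]$ with $\mathcal O$ unramified over $\Z_\ell$. Every $\mathcal O[P]$-lattice is a sum of copies of $\mathcal O$, $\mathcal O[e^{2\pi i/\ell}]$ and $\mathcal O[P]$ (Diederichsen--Reiner, see \cite[\S34]{CR}). The first of these has nonzero Tate cohomology in even degrees, and the second in odd degrees.

The fixed set of $P$ in $f_0^{-1}(1)$ is the Milnor fiber of the restriction of $f_0$ to the fixed subspace. This restriction has an isolated critical point. So the reduced homology of the fixed set is free and lies in a single degree ($-1$ if the set is empty). By the localization theorem \cite[VII.10]{Brown}, $\hat H^*(P,L_0)$ is a shift of the Tate cohomology of a lattice with trivial action, and therefore vanishes in one parity. Thus the first two types of summands cannot both occur, and the character again determines the module. The same holds for $L_0'$.

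We may now write $b'(x,y)=b(ux,y)$, where $u=u^*$ is a unit of $\mathcal E=\operatorname{End}_{\Z_\ell[\sigma]}(L_0\otimes\Z_\ell)$. Let $\mathcal J$ be the radical of $\mathcal E$. Since $\sigma-\sigma^*$ is a central unit, the involution either exchanges simple factors of $\mathcal E/\mathcal J$ or acts nontrivially on their centers. Hermitian forms over finite fields are classified by their rank, so we can arrange $u\equiv1\pmod{\mathcal J}$. The central element $\theta=(1-\sigma)^{-1}$ satisfies $\theta+\theta^*=1$. If $u=1+\delta$ with $\delta\in\mathcal J^j$, then $(1-\theta\delta)^*u(1-\theta\delta)\equiv1\pmod{\mathcal J^{2j}}$. Iteration gives the isometry.
\end{proof}

\subsection{Proof of Proposition \ref{isometry}}
Over $\Q$ the two triples are sums of hermitian spaces over cyclotomic fields. By Lemma \ref{local} and Landherr's local--global principle they are isomorphic, and we identify them. Their automorphism group $U$ is a product of unitary groups. Let $SU$ be the product of the special unitary groups and $\mathbb A$ the ring of finite ad\`eles. By Lemma \ref{local}, $L_0'=gL_0$ with $g\in U(\mathbb A)$. The abelian group
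\[
U(\mathbb A)\big/U(\Q)\,SU(\mathbb A)\operatorname{Stab}(L_0)
\]
is finite, by the finiteness of class numbers \cite[Theorem 5.1]{PR}. Let $K$ be its order.

Let $f$ be the sum of $K$ copies of $f_0$, three copies of $\langle5\rangle$, and at least two terms $\langle\ell_i\rangle$ with distinct primes $\ell_i>137$. Define $f'$ in the same way from $f_0'$. By Dirichlet's theorem the $\langle\ell_i\rangle$ can have any characters we wish. We can therefore achieve \eqref{hier}, and then any larger $m$ by adding variables of character $16$. Assertion (1) is clear. Assertion (2) holds because the order of each eigenvalue is divisible by $\ell_1\ell_2$.

We have $L=L_0^{\otimes K}\otimes M$ and $L'=\hat gL$, where $\hat g=g^{\otimes K}\otimes1$. The automorphism group $\hat U$ of $(L\otimes\Q,b,\sigma)$ is again a product of unitary groups. The three fifth powers contribute all the numbers $3/5,4/5,\ldots,12/5$ to $\operatorname{sp}$, and $\beta$ acts trivially on their variables. So we can change $\operatorname{sp}(\kappa)$ by $\pm1$ without changing the eigenvalue of $\sigma$. By fact (2), all the hermitian forms involved are indefinite. Strong approximation \cite[Theorem 7.12]{PR} then says that $S\hat U(\Q)$ is dense in $S\hat U(\mathbb A)$.

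The $K$ homomorphisms $\iota_j\colon U\to\hat U$ given by the tensor factors are conjugate under permutations of the factors. Hence $\hat g=\prod\iota_j(g)$ has the same determinants as $\iota_1(g^K)$. Since $\iota_1(SU)\subset S\hat U$, the choice of $K$ gives
\[
\hat g\in\hat U(\Q)\,S\hat U(\mathbb A)\operatorname{Stab}(L)=\hat U(\Q)\operatorname{Stab}(L).
\]
This proves (3).\qed

\section{Invariant knots and their smoothings}\label{knots}

From now on $f,f'$ are given by Proposition \ref{isometry}, with $m=k+1\equiv6\pmod8$. Then $\pi_{k-1}SO(k+1)=\pi_kSO(k+2)=0$, while $\pi_{k-1}SO(k)=\Z/2$ and $\pi_kSO(k+1)=\Z$ are generated by the tangent bundles of spheres.

All maps are equivariant and preserve orientations, and handles are attached in free $\Gamma$-orbits. We use handle theory and the Whitney trick in the quotients \cite{Milnor2,Wall}. Recall that $\operatorname{Wh}(\Z)=0$. Recall also the following consequence of handle trading, for a cobordism of dimension at least $6$ which has, like its two ends, fundamental group $\Z$ or $\Gamma$. If the relative homology of its universal covering is free of rank $r\ge3$ and lies in the middle degree, then $r$ handles of that index suffice to build it.

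Let $B$ be a Milnor ball of $f$. By Proposition \ref{isometry}(2), the link is a homotopy sphere \cite{Milnor1}. Let $\tilde f$ be a small generic semi-invariant perturbation of $f$. Since some variable has character $3$, the set $F=\tilde f^{-1}(0)\cap B$ is smooth, also at the origin. The critical points of $\tilde f$ are nondegenerate and form free orbits. The perturbations with smooth zero set form a connected set, so $(B,F)$ does not depend on $\tilde f$. We define $(B,F')$ in the same way from $f'$.

To \emph{add a trivial handle} to a pair is to form the connected sum with the standard pair $(S^{2k+2},S^k\times S^k)$ at the points of a free orbit.

\begin{proposition}\label{diffeo}
After adding the same number of trivial handles to each, $(B,F)$ and $(B,F')$ are equivariantly diffeomorphic.
\end{proposition}

We first attach a form to $(B,F)$. Let $Y$ be the quotient by $\Gamma$ of the exterior of $F$ in $B$. Its boundary is the union of $Y_0=(F\times S^1)/\Gamma$ and of the quotient $X$ of the link exterior. The space $X$ is the mapping torus of $\sigma$ on the Milnor fiber. The function $|\tilde f|$ shows that $Y$ is obtained from $Y_0$ by attaching $(k+1)$-handles, the thimbles. So $X$, $Y_0$ and $Y$ all have fundamental group $\Z=\langle s\rangle$, and $t=s^{17}$ is the meridian.

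Put $\Lambda=\Z[s^{\pm1}]$, with $\bar s=s^{-1}$, and denote universal coverings by tildes. The module $T=H_{k+1}(\tilde Y,\tilde Y_0)$ is free over $\Lambda$. The vanishing cycles form a basis of $H_k(F)$, so the boundary map $\partial$ gives
\[
T/(1-t)T=H_k(F),\qquad H_{k+1}(\tilde Y)=(1-t)T,\qquad H_k(\tilde Y)=0.
\]
Intersecting relative with absolute classes, we define
\[
A(x,y)=\sum_j\big(x\cdot s^j(1-t^{-1})y\big)\,s^j\qquad(x,y\in T).
\]
For $u\in H_k(F)$, let $\mathfrak q(u)\in\Z/2$ be the normal bundle of an embedded sphere representing $u$. This is a quadratic refinement of the intersection form.

\begin{lemma}\label{form}
The following assertions hold, and persist when trivial handles are added.
\begin{enumerate}
\item $A(x,y)=-t\,\overline{A(y,x)}$.
\item $A$ presents $H_k(\tilde X)=L$, and the Blanchfield pairing of $X$ is $(1-t)A^{-1}$ up to a fixed unit.
\item Modulo $1-t$, the form $\pm A$ is the equivariant intersection form of $F$.
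\item If $A(x,x)=\sum c_js^j$, then $\mathfrak q(\partial x)\equiv\sum_{i\le0}c_{17i}\pmod2$.
\end{enumerate}
A trivial handle adds the block $\left(\begin{smallmatrix}0&1\\-s&0\end{smallmatrix}\right)$ to $s^{-8}A$.
\end{lemma}
\begin{proof}
As $k+1$ is even, the intersection form on $(1-t)T$ is hermitian, which is (1). Duality identifies $H_{k+1}(\tilde Y,\tilde X)$ with the conjugate dual of $T$. Then (2) follows from the sequence
$0\to H_{k+1}(\tilde Y)\to H_{k+1}(\tilde Y,\tilde X)\to H_k(\tilde X)\to0$,
since the linking form of the boundary is the inverse of the intersection form. For (3), observe that $(1-t^{-1})y$ projects to the tube $\partial y\times S^1$ in $B\setminus F$.

By (1) and (3), both sides of (4) are $s$-invariant quadratic refinements of the same form. So it suffices to take for $x$ a thimble over a radial segment. The $c_{17i}$ are then computed in a neighborhood of the thimble and its tube, and are the same as for the function $\sum x_i^2$. In that case the form presents $\Z[t^{\pm1}]/(1-t)$. Hence $\sum c_{17i}t^i=\pm(1-t)$, and both sides of (4) equal $1$.

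A trivial handle adds to $Y$ two $(k+1)$-handles, whose cores are the standard discs bounded by the factors of $S^k\times S^k$. The proofs of (1)--(3) are unchanged. The two new classes are isotropic and orthogonal to the old ones, and $\mathfrak q$ vanishes on them. They pair to a unit, by (2). This gives (4) and the last assertion.
\end{proof}

\begin{lemma}\label{stableform}
After adding the same number of trivial handles, the forms $A,A'$ of $F,F'$ are isometric.
\end{lemma}
\begin{proof}
By Lemma \ref{form}(1), we can write $s^{-8}A=U-sU^*$ with $U=\sum_{j\geq1}U_js^j$. View $U$ as the expression $x^*Ux$. A term $s^jx^*Cy$ may be replaced by $-s^{1-j}y^*C^Tx$ without changing $A$, and trivial handles add terms $u^*v$ in new variables. Suppose that the top degree is $j\geq2$. Add $u^*v$, with vector variables, and substitute $u-s^{-1}x$ for $u$ and $v+s^{j-1}U_jx$ for $v$. This cancels $s^jx^*U_jx$ and creates terms of degrees $0$, $1$ and $j-1$ only. By induction we reach $s^{-8}A=sV-V^T$ with $V$ an integer matrix. The matrix $V-V^T$ is unimodular, since $1-\sigma$ is invertible on $L$. We obtain $V'$ from $A'$ in the same way.

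The Blanchfield pairing of a mapping torus is determined by the monodromy and the intersection form of the fiber. By Proposition \ref{isometry} and Lemma \ref{form}(2), the pairings defined by $V$ and $V'$ are isometric. Trotter's theorem \cite{Trotter} (see also \cite{Kearton}) states that such Seifert matrices are S-equivalent, that is, related by congruences, elementary enlargements and their inverses. Up to congruence over $\Lambda$, an elementary enlargement adds the block of Lemma \ref{form} to $sV-V^T$. The two modules have the same initial rank, so the numbers of handles agree.
\end{proof}

\subsection{Proof of Proposition \ref{diffeo}}
Add trivial handles and fix an isometry $T'\to T$. Let $r$ be the rank of $T$. Let $B_0$ be a small invariant ball about the origin, in which we identify $F$ and $F'$ with the same linear disc. Put $Z=F\setminus\operatorname{int}B_0$ and $Z'=F'\setminus\operatorname{int}B_0$. Each is built from the sphere $J=F\cap\partial B_0$ with $r$ orbits of $k$-handles.

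The product $(B\setminus\operatorname{int}B_0)/\Gamma$ is built from these $k$-handles and the $(k+1)$-handles of $Y$. So the image under $\partial$ of any basis of $T$ differs from the handle basis of $Z$ by a matrix which is trivial in $\operatorname{Wh}(\Gamma)$. The same holds for $T'$. Hence the induced isomorphism $H_k(F')\to H_k(F)$ is simple.

Let $\alpha_i\subset J$ be the framed attaching spheres of $Z'$. Choose immersed discs $d_i$ in $Z$, bounded by the $\alpha_i$, in the classes that correspond to the cores of the handles. Adding a double point if necessary, we may assume that the framing extends over $d_i$. For $(j,\gamma^l)\neq(i,1)$, the number $d_i\cdot\gamma^ld_j$ is the intersection number of the two classes in $F$, corrected by the linking number of $\alpha_i$ and $\gamma^l\alpha_j$. The parity of the number of double points of $d_i$ is the value of $\mathfrak q$, corrected by the framing of $\alpha_i$. By Lemma \ref{form}(3) and (4), all these numbers are the same as for the cores in $Z'$, so they vanish. The Whitney trick gives an embedding $Z'/\Gamma\to Z/\Gamma$ which is a simple homotopy equivalence. By the s-cobordism theorem we obtain a diffeomorphism $F'\to F$, and hence an identification $Y_0'=Y_0$.

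Now take the framed attaching spheres in $Y_0$ of the $(k+1)$-handles of $Y'$. They bound immersed discs $d_i$ in $Y$, in the classes given by the isometry. After adding double points, the framings extend. For two discs with disjoint boundaries,
\[
A(d_i,d_j)=(1-t)\sum_l(d_i\cdot s^ld_j)\,s^l+(\text{a term depending only on the boundaries}).
\]
We compare again with the cores in $Y'$. Since $1-t$ is not a zero divisor, all the equivariant intersection numbers vanish, including that of $d_i$ with its parallel copy. The self-intersection $w\in\Lambda/\{x-\bar x\}$ of $d_i$ thus satisfies $w+\bar w=0$, so $w=0$. The Whitney trick embeds $Y'$ in $Y$, relative to $Y_0$, as a homotopy equivalence. The complement is a relative h-cobordism with fundamental group $\Z$, hence a product.\qed

\medskip
Let $W$ be the pair $(B,F)$, with the handles just added and with the interior of $B_0$ removed. Let $\overline W$ be the same cobordism reversed. The next lemma allows us to cancel $W$.

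\begin{lemma}\label{cancel}
Let $C=(M,Z)$ be a compact pair with a free $\Gamma$-action, one boundary component of which is $\partial(B,F)$. Suppose that $M$ is $k$-connected, that $Z$ is $(k-1)$-connected, that $\pi_1(M\setminus Z)=\Z$, and that $\pi_j(M\setminus Z)=0$ for $2\le j\le k$. Then $\overline W\cup W\cup C$, where the first gluing is along $\partial B_0$, is diffeomorphic relative to the boundary to $C$ with $r$ trivial handles.
\end{lemma}
\begin{proof}
Starting from $\partial(B,F)$, we build $W$ with $r$ orbits of handle pairs $(D^k\times D^{k+2},D^k\times D^k)$, followed by $r$ orbits of $(k+1)$-handles in the exterior. Indeed, the homology that governs the second stage is dual to the free module $H_{k+1}(\tilde Y)$. Taking the product with an interval, we see that $\overline W\cup W\cup C$ is obtained from $C$ by the corresponding surgeries.

The first surgeries are on $(k-1)$-spheres of $Z$. These are unknotted and unlinked by general position, and their framings are unique. So we get the connected sum of $C$ with $r$ orbits of copies of $(S^k\times S^{k+2},S^k\times S^k)$. The exterior of each copy is homotopy equivalent to $S^k\times S^1$. By the hypotheses, $\pi_k$ of the new exterior maps isomorphically onto $\pi_k$ of the new ambient manifold, which is $\Z[\Gamma]^r$.

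The second surgeries are on $k$-spheres of this exterior. Since the ambient manifold of $W$ is a product, they form a basis of $\Z[\Gamma]^r$ with trivial Whitehead torsion. Handle slides turn it into the standard basis. In dimension $2k+2$, homotopic systems of $k$-spheres are isotopic, and the framings are again unique. So in each copy we perform the standard surgery on $S^k\times\{\mathrm{point}\}$, which gives $(S^{2k+2},S^k\times S^k)$.
\end{proof}

\section{Topological non-invariance of the algebraic multiplicity}\label{final}

\begin{theorem}\label{main}
For every sufficiently large $n$ divisible by $8$ there are polynomial vector fields on $\C^n$, with isolated zeros at the origin, whose foliations $\fol$ and $\fol'$ are topologically equivalent at $0$ and satisfy
\[
\nu(\fol',0)=\nu(\fol,0)+1 .
\]
The equivalence preserves the orientation of $\C^n$ and that of the leaves.
\end{theorem}

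We need one more piece of notation. The functions below are semi-invariant and holomorphic on a fixed neighborhood of $\B$. Suppose that the origin is the only singular zero of $g_0$, and let $B_1\subset\operatorname{int}\B$ be a Milnor ball of $g_0$. For $g$ close to $g_0$ we can choose an equivariant smooth map $\chi_g$ close to the identity and an invariant smooth function $u_g$ close to $1$, both trivial near $0$ and smooth in $g$, such that
\[
\hat g:=u_g\cdot(g\circ\chi_g)
\]
equals $g_0$ outside a compact subset of $\operatorname{int}B_1$. We call $\hat g$ the \emph{normalization} of $g$. After changing $x$ by $\chi_g$ and multiplying $y,c$ by $u_g^{1/2},u_g^{3/2}$, the normal form \eqref{cusp} holds with $\hat g$ in place of $g$.

The theorem will follow from two propositions.

\begin{proposition}\label{global}
There are a semi-invariant polynomial $G\in\m^4$ and an integer $N$ with the following property. Let $g_0\equiv G\pmod{\m^N}$ be sufficiently close to $G$. Let $g,g'$ be sufficiently close to $g_0$, with no singular zero other than $0$, and suppose that
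\[
g\equiv G+\delta f,\qquad g'\equiv G+\delta f'\pmod{\m^N},\qquad\delta\neq0 .
\]
Then there is an equivariant homeomorphism $\psi$ of $\B$, equal to the identity near $\partial\B$, which sends $\{\hat g=0\}$ onto $\{\hat g'=0\}$ and preserves their coorientations.
\end{proposition}

\begin{proposition}\label{foliated}
Let $(h_\lambda,Q_\lambda)$, $0\le\lambda\le1$, be a smooth path of pairs sufficiently close to $(3y^2,\partial_y)$. Suppose that the normalizations $\hat g_\lambda$ of the functions $g_{h_\lambda,Q_\lambda}$ are defined, and that the pairs are stable outside the interior of the box $\mathcal B=\{x\in\B,\ |c|\le\epsilon^3\}$. Suppose also that the zero sets of $\hat g_\lambda$ for $\lambda=0$ and $\lambda=1$ are related by a homeomorphism $\psi$ as above. Then $\fol_{h_0,Q_0}$ and $\fol_{h_1,Q_1}$ are topologically equivalent, by an equivalence preserving both orientations.
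\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Let $m=n-2$, and take $G,N$ from Proposition \ref{global}. Choose $d$ so large that $G,f,f'$ can be homogenized to degree $d$ and that Lemma \ref{generic} applies to $2N$-jets. Replace $G$ by a small multiple, which does not affect Proposition \ref{global}. Then $(3y^2+G,\partial_y)$ is close to $(3y^2,\partial_y)$.

Approximate it, keeping its $2N$-jet, by a pair $(h^\circ,Q^\circ)$ which is stable on $E\setminus p$. For small $\delta\neq0$, approximate in the same way $(h^\circ+\delta f,Q^\circ)$ by $(h,Q)$, and $(h^\circ+\delta f',Q^\circ)$ by $(h',Q')$. The foliations $\fol=\fol_{h,Q}$ and $\fol'=\fol_{h',Q'}$ have isolated singularities. Their multiplicities differ by one, by Lemma \ref{mult} and Proposition \ref{isometry}(1).

By Lemma \ref{normal}, Proposition \ref{global} applies to $g_0=g_{h^\circ,Q^\circ}$, $g=g_{h,Q}$ and $g'=g_{h',Q'}$. The segment from $(h,Q)$ to $(h',Q')$ is close to $(h^\circ,Q^\circ)$, so its pairs are stable outside a small neighborhood of $p$. Proposition \ref{foliated} gives the equivalence.
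\end{proof}

\subsection{Proof of Proposition \ref{global}}\label{proofglobal}
We first find trivial handles in complex hypersurfaces.

\noindent\emph{Assertion.} A smoothing of $g_*=x_1^3+\cdots+x_7^3+x_8^2+\cdots+x_m^2$ in its Milnor ball has a connected summand $(S^{2k+2},S^k\times S^k)$.

Indeed, the symmetric intersection form of $x_1^3+x_2^3+x_3^3$ has a nonzero radical, so its unimodular Seifert form has a primitive isotropic vector. It therefore contains two pairs of vectors with Seifert matrices $\left(\begin{smallmatrix}0&1\\ *&*\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}*&1\\ *&0\end{smallmatrix}\right)$. The Seifert form of $x_7^3$ has a matrix $\left(\begin{smallmatrix}*&1\\0&*\end{smallmatrix}\right)$. Tensor products give two classes in the Milnor fiber of $g_*$ with Seifert matrix $\pm\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. Represent them by embedded spheres meeting in one point. Two $(k-1)$-connected Seifert manifolds in $S^{2k+1}$ with the same matrix are isotopic \cite{Levine}. So a neighborhood of our spheres in the fiber is a standard punctured $S^k\times S^k$. A smoothing is isotopic to the fiber pushed into the ball, and pushing this neighborhood deeper than the rest splits off the summand.

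\smallskip
\noindent\emph{Choice of $G$.} Choose distinct primes $D_i$ with $a_iD_i\equiv3\pmod{17}$, larger than the orders of determinacy and the orders of the monodromies of $f$ and $f'$. Take a semi-invariant polynomial which agrees to high order with $\sum x_i^{D_i}$ at the origin, and which has zeros of type $g_*$ along $r$ free orbits. Here $r$ is the number in Lemma \ref{cancel}, which depends only on $f,f'$.

Let $G$ be a small generic semi-invariant perturbation with the same high jet at $0$. By Bertini's theorem, its zero set is irreducible and smooth outside $0$. By the Assertion, it contains $r$ trivial handles. After rescaling $x$, the zero set is transverse to $\partial\B$, and its part in $\B\setminus0$ is connected and contains these handles. Take $N$ larger than the order of determinacy of $G$ at $0$. Then $g_0$ has the same properties, and its singularity at $0$ is of type $\sum x_i^{D_i}$. The handles lie outside $B_1$.

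By equivariant finite determinacy (Moser's method with averaged vector fields), the germs of $g,g'$ at $0$ are equivariantly equivalent to $\delta f,\delta f'$. Let $C$ be the pair $(B_1,\{\hat g=0\})$ with a small Milnor ball of this germ removed, and define $C'$ from $g'$.

\smallskip
\noindent\emph{The pairs $C,C'$ satisfy the hypotheses of Lemma \ref{cancel}.} We check this for $C=(M,Z)$, where $M$ is a spherical shell. The Milnor fiber $\hat F$ of $g_0$ is the union of $Z$ and of the Milnor fiber of $f$ along a homotopy sphere. So $Z$ is $(k-1)$-connected and $H_k(\hat F)=L\oplus H_k(Z)$.

Up to homotopy, $M\setminus Z$ is the preimage of a punctured disc under $g|_{B_1}$. Its infinite cyclic covering $\Omega$ is obtained from $\hat F$ by attaching $(k+1)$-cells at the critical points. Hence $\Omega$ is $(k-1)$-connected, and $H_k(\Omega)$ is a quotient of $H_k(\hat F)$. On this quotient the deck transformation $t$ is induced by the monodromy along any loop that winds once around $0$.

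A small loop gives $\phi\oplus1$. A large loop gives the monodromy of $\sum x_i^{D_i}$. Their orders are coprime, so $t=1$ on $H_k(\Omega)$. But the eigenvalues of the second monodromy have order $\prod D_i$, which is not a prime power, so $1-t$ is surjective. Thus $H_k(\Omega)=0$, as required.

\smallskip
\noindent\emph{Construction of $\psi$.} Generic perturbations of $g$ and $g'$ can be joined, near $g_0$, by a path of semi-invariant functions with smooth zero sets. Normalize along this path. We obtain a diffeomorphism, relative to $\partial B_1$, between $(B,F)\cup C$ and $(B,F')\cup C'$. It persists after adding the handles of Proposition \ref{diffeo}.

The group of equivariant real linear automorphisms of $\C^m$ that preserve an invariant complex hyperplane is connected. So this diffeomorphism and that of Proposition \ref{diffeo} can both be taken to be the identity on $B_0$. Therefore, relative to $\partial B_1$,
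\[
\overline W\cup W\cup C\cong\overline{W'}\cup W'\cup C' .
\]
By Lemma \ref{cancel}, $C$ and $C'$ become diffeomorphic relative to $\partial B_1$ after adding $r$ trivial handles.

Outside $B_1$ the zero sets of $\hat g$ and $\hat g'$ coincide and contain $r$ trivial handles. By connectedness we can slide these handles into $C$ and into $C'$. This gives a diffeomorphism of pairs between the complements in $\B$ of the two small Milnor balls, equal to the identity near $\partial\B$. We extend it over the balls by the conical structures of $f$ and $f'$.\qed

\subsection{Proof of Proposition \ref{foliated}}
We construct a homeomorphism between neighborhoods of $E$ in $\mathcal V$ which preserves $E$ and sends $\G_0=\G_{h_0,Q_0}$ to $\G_1=\G_{h_1,Q_1}$. Write $g,g'$ for the functions $\hat g_\lambda$ at $\lambda=0,1$, and put $H_x(y)=y^3+g(x)y$ and $H'_x(y)=y^3+g'(x)y$.

\smallskip
\noindent\emph{Outside the box.} View the $\G_{h_\lambda,Q_\lambda}$ as one foliation of $\mathcal V\times[0,1]$. Call a real vector field a \emph{lift} if it projects to $\partial_\lambda$, preserves this foliation, and is tangent to $E\times[0,1]$.

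Near a stable point take a flow box with leaf coordinate $y$. By Weierstrass preparation and a translation of $y$, the set $E$ has an equation $y^j+c_{j-2}y^{j-2}+\cdots+c_0=0$, where the $c_i$ are first integrals. Stability says that they are part of a coordinate system for each $\lambda$. In such coordinates $\partial_\lambda$ is a lift, and we average it over the isotropy group. Near $E\cap\partial\mathcal B$ we use the lift
\[
\dot x=\dot c=0,\qquad \dot y=-\frac{y\,\partial_\lambda\hat g_\lambda}{3y^2+\hat g_\lambda}.
\]
Here $\dot y$ is understood to be zero for $x$ near $\partial\B$, where $\partial_\lambda\hat g_\lambda=0$. For $|c|$ near $\epsilon^3$ the denominator does not vanish.

The set $E$ is finite over the local leaf spaces. So a bump function with small support on such a leaf space extends by zero to a neighborhood of $E\times[0,1]$. We thus have partitions of unity which are constant along the leaves, and they glue lifts to a lift. We choose one that leaves the last formula unchanged near $\partial\mathcal B$. The time-one map $\Psi$ sends $\G_0$ to $\G_1$ near $E\setminus\operatorname{int}\mathcal B$. Near $E\cap\partial\mathcal B$ it has the form
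\begin{equation}\label{edge}
(x,c,y)\longmapsto(x,c,y'),\qquad H'_x(y')=H_x(y).
\end{equation}

\smallskip
\noindent\emph{Inside the box.} Since $\psi$ preserves coorientations, on $\B\setminus\{g=0\}$ we can write $g'\circ\psi=e^{\omega}g$. Here $\omega$ is continuous, invariant, and zero near $\partial\B$. Put
\[
b=|g(x)|^{3/2},\qquad b'=|g'(\psi x)|^{3/2},\qquad b''=2\max(b,b').
\]
Let $\vartheta_x(c)$ be $1$ for $|c|\le b$, be $0$ for $|c|\geq b''$, and be affine in $\log|c|$ in between. Define
\[
\theta_x(c)=e^{3\vartheta_x(c)\omega(x)/2}\,c .
\]
This is a homeomorphism of $\C$, since on the annulus $\log|\theta_x|$ increases affinely from $\log b'$ to $\log b''$.

The critical values of $H_x$ lie in $|c|<b$. So $\theta_x$ lifts to a homeomorphism $\tilde\theta_x$ with $H'_{\psi x}\circ\tilde\theta_x=\theta_x\circ H_x$. Over $|c|\le b$ the lift is $y\mapsto e^{\omega/2}y$. Over $|c|\geq b$ it is multiplication by $e^{\vartheta_x\omega/2}$, in the coordinates $H_x^{1/3}$ and $(H'_{\psi x})^{1/3}$ which are asymptotic to $y$.

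For $g(x)=0$ put $\theta_x=\tilde\theta_x=\mathrm{id}$. As $x$ approaches such a point, $b''\to0$ and both polynomials tend to $y^3$. Hence $\theta_x$ and $\tilde\theta_x$ depend continuously on $x\in\B$. Since $g,g'$ are small, $\theta_x(c)=c$ for $|c|\geq\epsilon^3/8$.

The Alexander trick gives an equivariant isotopy $\psi_\varrho$, fixed near $\partial\B$, with $\psi_\varrho=\psi$ for $\varrho\le\epsilon^3/4$ and $\psi_\varrho=\mathrm{id}$ for $\varrho\geq\epsilon^3/2$. Near $E\cap\mathcal B$ define $(x,c,y)\mapsto(x',c',y')$ by
\[
x'=\psi_{|c|}(x),\qquad c'=\theta_x(c),\qquad H'_{x'}(y')=\theta_x(H_x(y)).
\]
For $|c|\le\epsilon^3/4$ we take $y'=\tilde\theta_x(y)$. For $|c|>\epsilon^3/8$ we take the simple root $y'$ close to $y$. The two choices agree on the overlap.

The map $(x,c)\mapsto(x',c')$ is a homeomorphism of $\mathcal B$. So we have defined an equivariant local homeomorphism which sends leaves to leaves and maps $E\cap\mathcal B$ bijectively onto itself. It agrees with \eqref{edge} near $\partial\mathcal B$. Together with $\Psi$ it gives a local homeomorphism which is bijective on the compact set $E$, hence a homeomorphism between neighborhoods of $E$. It preserves both orientations, because $\Psi$ does.

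Punctured balls in $\C^n$ are simply connected. The homeomorphism therefore lifts through \eqref{cover}, and the lift extends continuously to the origin.\qed

\subsection{A consequence for non-isolated singularities}
For a compact connected component $C$ of the singular set of a foliation, the Milnor number along $C$ is the intersection number near $C$ of the defining section with the zero section \cite{FCR}.

\begin{corollary}\label{cor}
Let $\widetilde\fol,\widetilde\fol'$ be the transforms of the germs $\fol,\fol'$ constructed above by the blow-up of the origin. Their singular sets $C,C'$ are compact and connected, and $\mu(\widetilde\fol,C)\neq\mu(\widetilde\fol',C')$.
\end{corollary}
\begin{proof}
The initial part of $v$ is $\operatorname{in}(h)R$. The polynomial $\operatorname{in}(h)$ is divisible by $z$ and vanishes on the $z$-axis, so it vanishes on all the eigenspaces of $R$. Thus the exceptional divisor is invariant, and $C$ is its hypersurface $\operatorname{in}(h)=0$.

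Add to $v$ a small generic homogeneous field of degree $\nu=\nu(\fol,0)$. The transform of the new field has $\mu(\fol,0)-\nu^n$ zeros off the divisor and $1+\nu+\cdots+\nu^{n-1}$ zeros on it. Hence
\[
\mu(\widetilde\fol,C)=\mu(\fol,0)-(\nu^n-\nu^{n-1}-\cdots-1),
\]
and likewise for $\fol'$. The term in parentheses is strictly increasing for $\nu\geq2$, while $\mu(\fol,0)=\mu(\fol',0)$ by \cite[Theorem A]{CSL}.
\end{proof}

\begin{remark}
The dimension $n$ depends on the class number $K$ and on \eqref{hier}. It is very large, and we have not estimated it. Our construction says nothing about small dimensions, in particular about $n=2$. By \cite{Rosas1}, the equivalence of Theorem \ref{main} cannot be a $C^1$ diffeomorphism.
\end{remark}

\end{document}
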